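# What small separation forces: dimension, colouring numbers and fragility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a bounded degree graph with separation profile $o(n^{1-1/d})$ has asymptotic dimension at most $d$. Real hyperbolic spaces show that this is sharp. Without a degree bound, no unbounded upper bound on the separation profile forces finite asymptotic dimension. Together these results settle a question of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott. Our method also shows that polynomial expansion is equivalent to polynomially bounded strong colouring numbers, which solves a problem of Joret and Wood. Finally, we disprove Dvořák's conjecture that strongly sublinear separators imply fractional treewidth-fragility.

## 1. Introduction

The *separation profile* $\operatorname{sep}_G(n)$ of Benjamini, Schramm and Timár [1] is the least $k$ such that every subgraph $H\subseteq G$ with at most $n$ vertices has a set of at most $k$ vertices whose removal leaves components of size at most $|H|/2$. For a class of graphs, take the supremum over the class. A class has *strongly sublinear separators* if its profile is $O(n^{1-\varepsilon})$ for some $\varepsilon>0$.

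An *$r$-chain* is a sequence of vertices in which consecutive terms are at distance at most $r$. We have $\operatorname{asdim}G\le d$ if for every $r$ there are a number $D$ and a $(d+1)$-colouring of $V(G)$ such that every monochromatic $r$-chain has diameter at most $D$. For a class, $D$ must not depend on the graph.

### Asymptotic dimension

Separation and asymptotic dimension are two of the few known obstructions to coarse embeddings, and it is natural to ask how they constrain each other.

Hume [12] showed that bounded degree and finite Assouad–Nagata dimension force $\operatorname{sep}(n)=O(n/\log n)$. Le Coz [14] showed that asymptotic dimension gives no such bound. He constructed groups of asymptotic dimension one whose profiles are arbitrarily close to linear along a subsequence.

In the other direction, Bonamy et al. [2] asked whether strongly sublinear separators force finite asymptotic dimension; see also [5]. Finite dimension was known for bounded separation [1, 2], minor-closed classes [2], polynomial growth [15], and several geometric classes [5, 9]. To my knowledge the question was open even for Cayley graphs.

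**Theorem 1.** *Let $d\ge2$ be an integer and let $G$ have bounded degree. If $\operatorname{sep}_G(n)=o(n^{1-1/d})$, then $\operatorname{asdim}G\le d$. In particular, for $0<\varepsilon<1$,*
$$\operatorname{sep}_G(n)=O(n^{1-\varepsilon})\quad\Longrightarrow\quad \operatorname{asdim}G\le\lfloor1/\varepsilon\rfloor+1 .$$

A bounded degree graph quasi-isometric to $\mathbb H^{m}$ has asymptotic dimension $m$. Its profile has order $n^{1-1/(m-1)}$ for $m\ge3$, and order $\log n$ for $m=2$ [1]. So $o$ cannot be replaced by $O$, and the displayed bound is attained for every $\varepsilon$.

In particular, a finitely generated group of asymptotic dimension at least $m\ge3$ has, up to a constant and along a subsequence, at least the separation of $\mathbb H^m$. Theorem 1 extends to classes of bounded degree by taking disjoint unions. It also holds with an $L^p$-Poincaré profile in place of $\operatorname{sep}$, since these profiles dominate separation [13].

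Without a degree bound, the answer to the question is negative.

**Theorem 2.** *For every nondecreasing unbounded $f:\mathbb N\to[1,\infty)$ there is a subgraph-closed class of infinite asymptotic dimension in which every $n$-vertex graph has treewidth at most $f(n)$.*

This class has separation profile at most $f+1$. The result is optimal, because classes of bounded treewidth have asymptotic dimension at most one [2].

### Strong colouring numbers

A *depth-$r$ minor* of a finite graph $G$ is obtained from a subgraph by contracting disjoint connected subgraphs of radius at most $r$. Let $\nabla_r(G)$ be the maximum of $|E(H)|/|V(H)|$ over its simple depth-$r$ minors $H$. Dvořák and Norin [8] proved that strongly sublinear separators are equivalent to *polynomial expansion*, that is, to a polynomial bound on $\nabla_r$.

Fix a linear order on $V(G)$. A vertex $u\le v$ is *strongly $r$-reachable* from $v$ if some $v$–$u$ path of length at most $r$ has all its internal vertices greater than $v$. Let $\operatorname{scol}_r(G,\le)$ be the largest number of vertices strongly $r$-reachable from one vertex. Let $\operatorname{scol}_r(G)$ be the minimum over all orders.

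Joret and Wood asked whether polynomial expansion is equivalent to a polynomial bound on $\operatorname{scol}_r$; see [10, 3]. One direction is Norin's inequality $\nabla_r\le\operatorname{scol}_{4r}$ [10]. In the other direction, the known general bounds have the form $(r\nabla_r+2)^{O(r)}$, and the analogous statement for weak colouring numbers is false [11].

**Theorem 3.** *Let $G$ be a finite graph and put $b_r=\lceil\nabla_r(G)\rceil+1$. For every $r\ge1$,*
$$\operatorname{scol}_r(G)\le512\,r^2b_r^2 .$$
*Moreover, a single order satisfies $\operatorname{scol}_r(G,\le)\le1024\,r^4b_r^2$ for all $r\geq 1$.*

Thus strongly sublinear separators, polynomial expansion and polynomial strong colouring numbers are all equivalent. Orders that work for all $r$ at once were previously constructed, with superpolynomial bounds, by van den Heuvel and Kierstead [16].

### Fragility

A class is *fractionally treewidth-fragile* if for every $\delta>0$ there is a $k$ with the following property. Each graph $G$ in the class has a random vertex set $X$ such that $\operatorname{tw}(G-X)\le k$ always, and $\Pr(v\in X)\le\delta$ for every $v$.

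Dvořák [6] conjectured that strongly sublinear separators imply this property. He proved the conjecture for bounded degree [6]. In general, he obtained it with $k$ polylogarithmic in $|G|$ [7].

**Theorem 4.** *For every $\alpha\in(0,1)$ there are a constant $C$ and finite graphs $G_1,G_2,\dots$, with probability measures $w_S$ on $V(G_S)$, such that:*

1. *every subgraph of $G_S$ with $n\ge2$ vertices has treewidth at most $C\log^7n$;*
2. *$\min\{\operatorname{tw}(G_S[U]):w_S(U)\ge\alpha\}\to\infty$ as $S\to\infty$.*

If $\Pr(v\in X)\le1-\alpha$ for every $v$, then some outcome has $w_S(V(G_S)\setminus X)\ge\alpha$. So Dvořák's conjecture is false, even for polylogarithmic separators.

### Conventions

We write $B(v,r)$ for a closed ball and $N_r(A)$ for the closed $r$-neighbourhood of $A$. The power $G^r$ joins distinct vertices at distance at most $r$.

We use the following standard facts about treewidth.

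- It does not increase under taking minors or gluing graphs along a clique.
- Adding $k$ vertices increases it by at most $k$.
- In a tree-decomposition, every clique lies in a bag.
- A graph of treewidth $t$ has at most $t|V|$ edges.

## 2. The feedback lemma

Theorems 1 and 3 rest on the same idea. We would like to remove a small set of troublesome vertices, place it on a higher level, and repeat. However, the treatment of a higher level can force additional vertices into the levels below it, which spoils the work already done there. We therefore treat every level by an online procedure and let all the procedures run until they stabilize.

An *online rule of rate $\eta$* on a finite set $V$ receives an increasing sequence of subsets $A\subseteq V$, one at a time. After each input it outputs a set $\Psi\subseteq V$. The outputs must also increase, and must always satisfy $|\Psi|\le\eta|A|$. Repetitions are allowed in both sequences.

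**Lemma 5.** *Let $N$ be an inclusion-preserving map on subsets of $V$, with $A\subseteq N(A)$ and $|N(A)|\le\beta|A|$, where $\beta\geq1$. Let $\mathcal R_0,\mathcal R_1,\dots$ be online rules of rate $\eta=1/(4\beta)$. Then the rules can be given finite input sequences whose last inputs $A_i$ and last outputs $\Psi_i$ satisfy*
$$A_0=V,\qquad \Psi_i\subseteq A_{i+1},\qquad N(A_{i+1})\subseteq A_i,\qquad A_i=\varnothing\ \text{ for large }i.$$

*Proof.* Start with $A_0=V$ and all other $A_i$ empty. In each round, feed the current $A_i$ to $\mathcal R_i$ for every $i$, and obtain $\Psi_i$. Empty inputs give empty outputs, so only finitely many $\Psi_i$ are nonempty. Keep $A_0=V$, and recompute the other sets in decreasing order of index by
$$A_{i+1}=\Psi_i\cup N(A_{i+2}),$$
starting from empty sets at large indices.

All the sets grow from round to round, so $|\Psi_i|\le\eta|A_i|$ still holds after the recomputation. Downward induction now gives $|A_{i+1}|\le2\eta|A_i|$. Indeed,
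$$|A_{i+1}|\le\eta|A_i|+\beta|A_{i+2}|\le\eta|A_i|+2\beta\eta|A_{i+1}|=\eta|A_i|+\tfrac12|A_{i+1}|.$$
Hence $A_i$ is always empty for $i>\log_2|V|$. It follows that some round changes no $A_i$. Stop after that round. ∎

## 3. Separation bounds dimension

For real $s\ge1$, let $\theta_G(s)$ be the least number with the following property. Every finite $A\subseteq V(G)$ has a subset $X$ with $|X|\le\theta_G(s)|A|$ such that all components of $G[A\setminus X]$ have at most $s$ vertices.

**Lemma 6.**

(a) *If $\operatorname{sep}_G(n)=o(n^{1-1/d})$, then $\theta_G(s)=o(s^{-1/d})$.*

(b) *If $G$ has maximum degree at most $\Delta$, then $\theta_{G^w}\le(\Delta+1)^{2w}\theta_G$.*

*Proof.* (a) This is the usual Lipton–Tarjan recursion. Put $\kappa=\sup_{n>s}\operatorname{sep}_G(n)/n^{1-1/d}$. While some component has $m>s$ vertices, split it into components of at most half its size by removing at most $\kappa m^{1-1/d}$ vertices. Charge $\kappa m^{-1/d}$ to each of its vertices. The total charge to any vertex is at most $\kappa s^{-1/d}/(1-2^{-1/d})$, and $\kappa\to0$ as $s\to\infty$.

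(b) Apply the definition of $\theta_G(s)$ to $N_w(A)$, obtaining a set $X_0$. Put $X=A\cap N_w(X_0)$. Two vertices of $A\setminus X$ at distance at most $w$ are joined by a path in $N_w(A)\setminus X_0$. So the components of $G^w[A\setminus X]$ have size at most $s$. ∎

The next lemma says that small separators let us control volume growth online.

**Lemma 7.** *Let $F$ be a finite graph, and let $R\ge1$ and $M\ge2$ be integers. There is an online rule of rate $4(R+1)\theta_F(M/2)$ such that, after each input, every ball of radius $R$ in the graph $F[A\setminus\Psi]$ has fewer than $M$ vertices.*

*Proof.* Each vertex carries a load, initially zero and retained between inputs. Let $\Psi$ be the set of vertices with load at least $M$.

While the conclusion fails, choose a rooted tree in $F[A\setminus\Psi]$ with exactly $M$ vertices and depth at most $R$. For each of its $M$ vertices $a$, add one to the load of every vertex on the path from the root to $a$. The root enters $\Psi$, so the procedure terminates. All loads stay below $2M$.

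Suppose $t$ trees have been used so far. They all lie in the current set $A$. The total load is at most $tM(R+1)$, so $|\Psi|\le t(R+1)$.

Choose $X\subseteq A$ with $|X|\le\theta_F(M/2)|A|$ such that the components of $F[A\setminus X]$ have size at most $M/2$. In each tree, at least $M/2$ of the $M$ paths meet $X$. Counting the load on $X$ gives $tM/2\le2M|X|$. Hence $|\Psi|\le4(R+1)|X|$. ∎

We also need a single-scale form of Papasoglu's theorem [15]. The proof is his minimal separator argument.

**Lemma 8.** *Suppose every ball of radius $R$ in a finite graph $F$ has fewer than $\binom{R+d}{d}$ vertices. Then $F$ has a $d$-colouring in which each monochromatic component lies in a ball of radius $R$.*

*Proof.* Put $S_0=V(F)$. Let $S_{j+1}$ be a smallest subset of $S_j$ such that each component of $F[S_j\setminus S_{j+1}]$ lies in a ball of radius $R$ of $F$.

Fix a vertex $v$ and an integer $0\le\rho\le R$. Let $\Sigma_\rho$ be the sphere of radius $\rho$ about $v$. The set $(S_{j+1}\setminus B(v,\rho))\cup(S_j\cap\Sigma_\rho)$ is also admissible. Indeed, each component it leaves lies either in $B(v,\rho)$ or in a component of $F[S_j\setminus S_{j+1}]$. By minimality,
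$$|S_{j+1}\cap B(v,\rho)|\le|S_j\cap\Sigma_\rho|.$$

Suppose $v\in S_d$. Summing over radii and using induction on $k$, we get
$$|S_{d-k}\cap B(v,\rho)|\ge\binom{\rho+k}{k}\qquad(0\le k\le d,\ 0\le\rho\le R).$$
The case $k=d$, $\rho=R$ contradicts the hypothesis. Thus $S_d$ is empty, and the sets $S_j\setminus S_{j+1}$ for $0\le j<d$ are the required colour classes. ∎

**Proposition 9.** *Given $d$, $\Delta$ and a function $\theta(s)=o(s^{-1/d})$, there is a number $D$ with the following property. Every finite graph $H$ with maximum degree at most $\Delta$ and $\theta_H\le\theta$ has a $(d+1)$-colouring whose monochromatic components have diameter at most $D$ in $H$.*

*Proof.* We first construct a slowly varying height function whose level sets need only $d$ colours. These level sets play the role of horospheres. We then assemble them using one extra colour. Steps 2 and 3 adapt the proof of the Hurewicz theorem in [4].

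**Step 1: the levels.** Put $W=d+2$, $\beta=(\Delta+1)^W$ and $\eta=1/(4\beta)$. Since $\binom{R+d}{d}\ge R^d/d!$, for every $w\geq1$ we can choose $R=R(w)$ such that $M=M(w)=\binom{R+d}{d}$ satisfies
$$4(R+1)(\Delta+1)^{2w}\,\theta(M/2)\le\eta.$$
Define
$$w_0=3,\qquad D_0=2w_0R(w_0),\qquad w_1=D_0+6,\qquad D_1=2w_1R(w_1).$$
These constants do not depend on $H$.

Let $\mathcal R_i$ be the rule of Lemma 7 for the graph $H^w$ with parameters $R(w),M(w)$, where $w=w_0$ for even $i$ and $w=w_1$ for odd $i$. By Lemma 6(b), it has rate $\eta$. Apply Lemma 5 with $N=N_W$. Put $L_i=A_i\setminus A_{i+1}$, and let $h(v)=i$ for $v\in L_i$. Since $N_W(A_{i+1})\subseteq A_i$,
$$\operatorname{dist}(u,v)\le W\quad\Longrightarrow\quad|h(u)-h(v)|\le1. \tag{1}$$

Since $L_i\subseteq A_i\setminus\Psi_i$, Lemma 8 applies to $H^w[L_i]$. Combining the colourings of the levels gives $c:V(H)\to\{1,\dots,d\}$ such that:

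- monochromatic $w_0$-chains within one even level have diameter at most $D_0$;
- monochromatic $w_1$-chains within one odd level have diameter at most $D_1$.

**Step 2: two consecutive levels.** Consider a $c$-monochromatic $3$-chain contained in two consecutive levels. Each of its runs in the even level has diameter at most $D_0$. Its terms in the odd level therefore form a $w_1$-chain. So the whole chain has diameter at most
$$D_2=D_1+2D_0+6.$$

**Step 3: the final colouring.** For $0\le j\le d+1$, let $h_j(v)$ be the maximum of $h$ on $B(v,j)$. By (1),
$$h(v)=h_0(v)\le h_1(v)\le\dots\le h_{d+1}(v)\le h(v)+1.$$
Thus $h_j(v)\ne h_{j-1}(v)$ for at most one $j\in\{1,\dots,d+1\}$.

Let $\Lambda(v)$ be the set of values of $c$ on $B(v,1)$, together with $d+1$ if there is only one such value. Then $|\Lambda(v)|\ge2$. We can therefore give $v$ a new colour $j\in\Lambda(v)$ with $h_j(v)=h_{j-1}(v)$.

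Let $Q$ be a component of the new colour $j$. For adjacent $u,v\in Q$ we have $h_j(u)=h_{j-1}(u)\le h_j(v)$, and symmetrically. Hence $h_j$ has a constant value $i$ on $Q$.

Let $v\in Q$ and $u\in B(v,1)$. Then $h(u)\le i$. Also, $u$ is within distance $j+1\le W$ of a vertex of height $i$, so $h(u)\ge i-1$. Thus $N_1(Q)$ lies in two consecutive levels.

If $j=d+1$, then $c$ is constant on $Q$, and Step 2 gives $\operatorname{diam}Q\le D_2$. If $j\le d$, choose for every $v\in Q$ a vertex $v'\in B(v,1)$ with $c(v')=j$. This sends paths in $Q$ to $c$-monochromatic $3$-chains in $N_1(Q)$. So $\operatorname{diam}Q\le D_2+2$. ∎

*Proof of Theorem 1.* Fix $r$. The graph $G^r$ has bounded degree, and $\theta_{G^r}(s)=o(s^{-1/d})$ by Lemma 6. By Proposition 9 and the degree bound, its finite induced subgraphs have $(d+1)$-colourings with monochromatic components of uniformly bounded size. By compactness, so does $G^r$. In this colouring, monochromatic $r$-chains of $G$ have uniformly bounded diameter. ∎

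## 4. Unbounded degree

We cover a cube by layers of boxes, each layer much finer than the preceding one. Distances in the cube are taken in the supremum norm.

**Lemma 10.** *Let $g:\mathbb N\to[1,\infty)$ be nondecreasing and unbounded. For every integer $q\ge0$ and every $\mu>0$, the cube $[0,1]^q$ has a finite cover by closed boxes of diameter at most $\mu$ whose intersection graph $\Gamma$ has these properties:*

- *every clique has at most $2^q$ vertices;*
- *every $n$-vertex subgraph has treewidth at most $qg(n)+2^q$.*

*Proof.* For $q=0$, use a single point. For $q\ge1$, fix an integer $m\ge1/\mu$. By induction, choose covers $\mathcal U_1,\dots,\mathcal U_m$ of $[0,1]^{q-1}$ successively, all with boxes of diameter at most $\mu$. After choosing $\mathcal U_i$, fix:

- a number $\lambda_i>0$ smaller than the distance between any two disjoint boxes of $\mathcal U_i$;
- an integer $t_i>t_{i-1}$, where $t_0=0$, with $g(t_i)\ge|\mathcal U_1|+\dots+|\mathcal U_i|$.

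Require the boxes of all later covers to have diameter at most $\lambda_i/t_i$.

The $i$th *layer* of the new cover consists of the boxes $U\times[(i-1)/m,i/m]$ with $U\in\mathcal U_i$. A clique meets at most two layers, so it has at most $2^q$ vertices.

Let $F$ be an induced subgraph of $\Gamma$ with $n$ vertices. Delete the layers $i$ with $t_i\le n$. This removes at most $g(n)$ vertices. Call the remaining graph $F'$.

Let $i$ be an undeleted layer. A connected subgraph of $F'$ in the layers above $i$ has fewer than $t_i$ boxes. Its projection to $[0,1]^{q-1}$ therefore has diameter at most $\lambda_i$. By the choice of $\lambda_i$, its neighbours in layer $i$ form a clique.

Now let $Q$ be a component of the part of $F'$ in layers $\ge i$. Let $K$ be its set of neighbours in layer $i-1$ of $F'$. By the preceding paragraph, $K$ is a possibly empty clique, so $|K|\le2^{q-1}$. The graph induced by $K$ and the layer-$i$ vertices of $Q$ has treewidth at most
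$$\big((q-1)g(n)+2^{q-1}\big)+2^{q-1}=(q-1)g(n)+2^q.$$
We obtain $F'[Q\cup K]$ from this graph by gluing on the corresponding graphs $F'[Q'\cup K']$ for layer $i+1$ along the cliques $K'$. Downward induction on $i$ gives $\operatorname{tw}(F')\le(q-1)g(n)+2^q$. Restoring the deleted vertices proves the lemma. ∎

*Proof of Theorem 2.* Take $g=\sqrt f$. For each $q\ge1$, choose an integer $\ell_q$ such that $qg(n)+2^q\le f(n)$ for all $n\ge\ell_q$. Let $G_{q,\mu}$ be the graph $\Gamma$ of Lemma 10 with every edge replaced by a path of length $\ell_q$. Let $\mathcal C$ consist of all subgraphs of all these graphs.

An $n$-vertex subgraph of $G_{q,\mu}$ is a forest if $n<\ell_q$. In general, it arises from a subgraph of $\Gamma$ with at most $n$ vertices by subdividing edges and adding pendant or isolated paths. So its treewidth is at most $qg(n)+2^q$. For every $n$, then, its treewidth is at most $f(n)$.

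Now colour $G_{q,\mu}$ with $q$ colours. This also colours $\Gamma$. For each monochromatic component of $\Gamma$, take the union of its boxes. These closed sets cover $[0,1]^q$, and every point lies in at most $q$ of them.

Lebesgue's covering theorem states that in any such finite closed cover, some member meets two opposite faces of the cube. The corresponding component has diameter at least $1/\mu-1$ in $\Gamma$. Hence $G_{q,\mu}$ has a monochromatic $\ell_q$-chain of diameter at least $1/\mu-1$. Letting $\mu\to0$ gives $\operatorname{asdim}\mathcal C\ge q$, and $q$ was arbitrary. ∎

## 5. Strong colouring numbers

Say that $v$ *reaches $a$ past $\Psi$* if there is a $v$–$a$ path of length at most $r$ whose vertices other than $a$ avoid $\Psi$. The endpoint $a$ is allowed to lie in $\Psi$.

**Lemma 11.** *Let $G$ be finite, let $r\geq1$ and $b=b_r$, and let $M\ge16rb$ be an integer. There is an online rule of rate $128r^2b^2/M$ such that, after each input, every $v\notin\Psi$ reaches fewer than $M$ vertices of $A\setminus\{v\}$ past $\Psi$.*

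*Proof.* As in Lemma 7, keep a load on each vertex, and let $\Psi$ be the set of vertices with load at least $M$.

While some $v$ violates the conclusion, run a breadth-first search from $v$ without expanding the vertices of $\Psi$. This gives a tree $T$ rooted at $v$, of depth at most $r$, with $M$ designated *terminals* in $A\setminus\{v\}$. For a terminal $a$, let $P_{T,a}$ be the path in $T$ from the root to $a$, **with $a$ removed**. It has at most $r$ vertices and avoids the current $\Psi$.

For each terminal $a$, add one to the load of every vertex of $P_{T,a}$. The root enters $\Psi$, so the procedure terminates. All loads stay below $2M$.

If $t$ trees have been used so far, then $|\Psi|\le rt$. It suffices to prove
$$t\le128\,rb^2|A|/M. \tag{2}$$
We do this by extracting a random depth-$r$ minor.

**Sampling.** Independently sample each tree with probability $p=1/(32rb)$ and each vertex of $A$ with probability $q=4b/M$. Let $t'$ be the number of sampled trees and $A'$ the set of sampled vertices.

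A pair $(T,a)$, where $a$ is a terminal of $T$, is *active* if both $T$ and $a$ are sampled. An active pair is *clean* if:

1. $P_{T,a}$ avoids $A'$;
2. $P_{T,a}$ avoids $P_{T',a'}$ for every active pair $(T',a')$ with $T'\ne T$ and $a'\ne a$.

Condition on $(T,a)$ being active. The first requirement fails with probability at most $rq\le1/4$. By the load bound, at most $2rM$ pairs have a path meeting $P_{T,a}$. So the second requirement fails with probability at most $2rMpq=1/4$. The number $Y$ of clean pairs therefore satisfies
$$\mathbb EY\ge tMpq/2=2bpt. \tag{3}$$

**The minor.** Let $Z_T$ be the set of vertices that lie in $P_{T,a}$ for at least two clean pairs $(T,a)$. This set is closed under taking ancestors in $T$. It is nonempty exactly when $T$ has at least two clean pairs, and it is then a subtree of radius at most $r$.

For $a\in A'$, put
$$Z_a=\{a\}\cup\bigcup_{T:\,(T,a)\text{ clean}}(P_{T,a}\setminus Z_T).$$
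Each $P_{T,a}\setminus Z_T$ is a final segment of $P_{T,a}$. Hence $Z_a$ is connected and has radius at most $r$.

We check that all these sets are disjoint. By requirement 1, no vertex of $A'$ lies on the path of a clean pair.

Suppose $x\in Z_T$ lies on $P_{T',a'}$ for a clean pair with $T'\ne T$. One of the two terminals witnessing $x\in Z_T$ differs from $a'$, which contradicts requirement 2. So $Z_T$ is disjoint from every other $Z_{T'}$ and from every $Z_a$.

Suppose $x\in Z_a\cap Z_{a'}$ with $a\ne a'$. Then $x$ lies in both $P_{T,a}\setminus Z_T$ and $P_{T',a'}\setminus Z_{T'}$ for some clean pairs. Requirement 2 forces $T=T'$. But then $x\in Z_T$, a contradiction.

If $Z_T$ is nonempty, it is adjacent to $Z_a$ for every clean pair $(T,a)$. Contracting the sets therefore gives a simple depth-$r$ minor with at most $t'+|A'|$ vertices and at least $Y-t'$ edges. Consequently $Y\le b(t'+|A'|)$.

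Taking expectations and using (3), we get $2bpt\le bpt+bq|A|$. Thus $t\le(q/p)|A|$, which is (2). ∎

*Proof of Theorem 3.* With $M=512r^2b_r^2$, the rule of Lemma 11 has rate $1/4$. Apply Lemma 5 with a copy of this rule at every level and with $N$ the identity. This gives $V(G)=A_0\supseteq A_1\supseteq\cdots$, with $\Psi_i\subseteq A_{i+1}$. Order the vertices so that, for every $i$, those of $A_{i+1}$ precede those of $A_i\setminus A_{i+1}$.

Let $v\in A_i\setminus A_{i+1}$, and let $u\neq v$ be strongly $r$-reachable from $v$. Since $u<v$, we have $u\in A_i$. Every other vertex of the witnessing path is at least $v$ in the order. It therefore lies outside $A_{i+1}$, and so outside $\Psi_i$. Thus $v$ reaches $u$ past $\Psi_i$. There are fewer than $M$ such vertices $u$, so $\operatorname{scol}_r(G,\le)\le M$.

For the second assertion, run the rules for all $r\ge1$ side by side at each level, with $M_r=1024r^4b_r^2$, and output the union of their outputs. The combined rate is $\sum_r1/(8r^2)<1/4$. The same argument now applies to every $r$ at once. ∎

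## 6. A counterexample to fractional fragility

A *$k$-system* $\mathcal H=(V,E)$ consists of a finite set $V$ and a nonempty finite indexed family $E$ of $k$-element subsets, called hyperedges. Repetitions are allowed. Let $\tau_{\mathcal H}(m)$ be the largest treewidth of a graph on $V$ obtained by turning at most $m$ hyperedges into cliques. Thus $\tau_{\mathcal H}(0)=0$.

A *selection* $\sigma$ assigns to every $e\in E$ a subset $\sigma(e)\subseteq e$. Its *density* is the average of $|\sigma(e)|/k$ over $e\in E$. Its *incidence graph* $I(\sigma)$ is the bipartite graph on $V\sqcup E$ that joins each $e$ to the members of $\sigma(e)$.

For $n\geq2$, we define an $n$-system $\Phi_n\mathcal H$. The construction is in the spirit of those of Zykov and Tutte for triangle-free graphs of large chromatic number.

- For every word $\pi$ over the alphabet $E$ of length at most $n-1$, take a copy $V_\pi=\{\pi\}\times V$ of $V$. These copies form the vertex set.
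- For every word $e_1\cdots e_n$ and every choice of $x_i\in e_i$, take the hyperedge
$$\{(e_1\cdots e_{i-1},x_i):1\le i\le n\}.$$
We call $e_1\cdots e_n$ the *word* of this hyperedge.

Each new hyperedge meets each copy of $V$ at most once. So at least two new hyperedges are needed to simulate an old one. The next lemma makes this precise.

**Lemma 12.** $\tau_{\Phi_n\mathcal H}(m)\le\tau_{\mathcal H}(\lfloor m/2\rfloor)+nk$.

*Proof.* Let $\mathcal T$ be a family of at most $m$ hyperedges of $\Phi_n\mathcal H$. For $|\pi|\le n-1$ and $e\in E$, let $J(\pi e)$ be the set of vertices of $V_\pi$ that lie in a member of $\mathcal T$ whose word begins with $\pi e$. Then $J(\pi e)\subseteq\{\pi\}\times e$.

If $|J(\pi e)|\ge2$, at least two members of $\mathcal T$ have words beginning with $\pi e$. For fixed $\pi$, this happens for at most $\lfloor m/2\rfloor$ choices of $e$. Let $F_\pi$ be the graph on $V_\pi$ obtained by making each $J(\pi e)$ a clique. It follows that $\operatorname{tw}(F_\pi)\le\tau_{\mathcal H}(\lfloor m/2\rfloor)$.

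Put $K_\varnothing=\varnothing$ and $K_{\pi e}=K_\pi\cup J(\pi e)$, so that $|K_\pi|\le nk$. Form $F_\pi^+$ from $F_\pi$ by adding $K_\pi$ as a clique joined to all of $V_\pi$. Then
$$\operatorname{tw}(F_\pi^+)\le\tau_{\mathcal H}(\lfloor m/2\rfloor)+nk.$$

Take the union of the graphs $F_\pi^+$ in order of increasing $|\pi|$. Each $F_{\pi e}^+$ meets the preceding union exactly in $K_{\pi e}$, which is a clique in both $F_\pi^+$ and $F_{\pi e}^+$. So the union satisfies the same treewidth bound. Finally, a member of $\mathcal T$ with word $e_1\cdots e_n$ is a clique in $F^+_{e_1\cdots e_{n-1}}$. ∎

On the other hand, dense selections can be transferred back to $\mathcal H$ with almost no loss. Put
$$\gamma(n)=\frac1n+\sqrt{\frac{\ln n}{2n}}.$$

**Lemma 13.** *Let $\sigma$ be a selection on $\Phi_n\mathcal H$ of density $a>\gamma(n)$. Then $\mathcal H$ has a selection $\sigma'$ of density at least $a-\gamma(n)$ such that $I(\sigma')$ is a minor of $I(\sigma)$.*

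*Proof.* Call two vertices *linked* if both lie in $\sigma(T)$ for some hyperedge $T$. Say that a vertex $(\pi',v)$ is *below* a word if $\pi'$ begins with, or equals, that word.

For $|\pi|\le n-2$ and $e\in E$, choose a vertex $y_{\pi e}$ below $\pi e$ that is linked to as many vertices of $\{\pi\}\times e$ as possible. Define a selection $\sigma_\pi$ on $\mathcal H$ by
$$\sigma_\pi(e)=\{x\in e:(\pi,x)\text{ is linked to }y_{\pi e}\}.$$
For $|\pi|=n-1$, let $\sigma_\pi$ be the empty selection.

Fix $\pi$ with $|\pi|\le n-2$. For each $e$, consider the star in $I(\sigma)$ formed by $y_{\pi e}$ and its neighbours. These neighbours are hyperedges whose words begin with $\pi e$. So the stars for distinct $e$ are disjoint, and they avoid $V_\pi$. Contracting them shows that $I(\sigma_\pi)$ is a minor of $I(\sigma)$.

It remains to find a word $\pi$ for which $\sigma_\pi$ has density at least $a-\gamma(n)$. Since this number is positive, such a word automatically has length at most $n-2$.

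Choose $e_1,\dots,e_n$ independently and uniformly from $E$. Then choose the $x_i\in e_i$ independently and uniformly. Put $v_i=(e_1\cdots e_{i-1},x_i)$. The set $T=\{v_1,\dots,v_n\}$ is a uniformly random hyperedge.

Condition on $e_1,\dots,e_n$, and write $\mathbb E'$ for the conditional expectation. Set
$$\beta_i=|\sigma_{e_1\cdots e_{i-1}}(e_i)|/k,\qquad\beta=\sum_i\beta_i.$$
Let $Z_j$ count the indices $i<j$ such that $v_i$ is linked to $v_j$. By considering the last selected vertex of $T$, we see that
$$|\sigma(T)|\le1+\max_jZ_j .$$

Given also $x_j$, the variable $Z_j$ is a sum of at most $n$ independent indicators. The $i$th indicator has mean at most $\beta_i$, because $v_j$ is below $e_1\cdots e_i$. Hoeffding's lemma gives $\mathbb E'e^{t(Z_j-\beta)}\le e^{nt^2/8}$ for all $t>0$. By Jensen's inequality,
$$\mathbb E'\max_j(Z_j-\beta)\le\frac1t\ln\sum_j\mathbb E'e^{t(Z_j-\beta)}\le\frac{\ln n}t+\frac{nt}8 .$$

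Take $t=\sqrt{8\ln n/n}$, remove the conditioning, and divide by $n$. This yields
$$a\le\gamma(n)+\frac1n\sum_{i=1}^n\mathbb E\beta_i .$$
Since $\mathbb E\beta_i$ is the average density of $\sigma_\pi$ over the words of length $i-1$, the required word exists. ∎

*Proof of Theorem 4.* Put $n_s=n_0(s+1)^3$. Since $\gamma(n)\le n^{-2/5}$ for large $n$, we can choose the integer $n_0$, depending only on $\alpha$, so that
$$\sum_{s\ge0}\gamma(n_s)\le\alpha/2.$$

Fix $S\geq1$. Let $\mathcal H_S$ have $n_S$ vertices and $n_S$ hyperedges, each equal to the whole vertex set. For $s=S-1,\dots,0$, put $\mathcal H_s=\Phi_{n_s}\mathcal H_{s+1}$. Thus $\mathcal H_s$ is an $n_s$-system.

Let $G_S$ be the graph obtained by turning every hyperedge of $\mathcal H_0$ into a clique. Let $w_S$ be the law of a uniformly random vertex of a uniformly random hyperedge of $\mathcal H_0$.

**Small subgraphs have small treewidth.** Iterate Lemma 12, using $\tau(0)=0$ and $\tau_{\mathcal H_S}\le n_S$. For $m\geq1$ this gives
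$$\tau_{\mathcal H_0}(m)\le\sum_{0\le s\le\log_2m}n_sn_{s+1}=O(\log^7(2m)),$$
uniformly in $S$. The edges of an $n$-vertex subgraph of $G_S$ are covered by at most $n^2$ hyperedges. This proves assertion 1.

**Heavy sets have large treewidth.** Suppose $w_S(U)\ge\alpha$. The selection $\sigma(e)=e\cap U$ on $\mathcal H_0$ has density $w_S(U)$. Each $\sigma(e)$ is a clique of $G_S[U]$, so we can attach a leaf bag $\sigma(e)\cup\{e\}$ to a tree-decomposition of $G_S[U]$. Hence
$$\operatorname{tw}I(\sigma)\le\operatorname{tw}(G_S[U])+1.$$

Applying Lemma 13 a total of $S$ times gives a selection $\sigma'$ on $\mathcal H_S$, of density at least $\alpha/2$, such that $I(\sigma')$ is a minor of $I(\sigma)$. The graph $I(\sigma')$ has $2n_S$ vertices and at least $\alpha n_S^2/2$ edges. Its treewidth is therefore at least $\alpha n_S/4$. We conclude that
$$\operatorname{tw}(G_S[U])\ge\alpha n_S/4-1,$$
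which tends to infinity with $S$. ∎
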